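\documentclass{amsart}
\usepackage{amssymb,amsfonts}
\usepackage{enumerate}
\usepackage{mathrsfs}

\newcommand{\Nat}{\mathbb N}
\newcommand{\pp}{\mathfrak p}
\newcommand{\jj}{\mathfrak j}
\newcommand{\dd}{\partial}
\DeclareMathOperator{\val}{val}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title[Lower sets of derivatives]{A primitive recursive bound for lower sets of
derivatives with application to the differential Nullstellensatz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We bound the lower sets in $\Nat^m$ formed by the parametric derivatives of a
component of a system of polynomial partial differential equations. For a system
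of order $r$ in $n$ unknowns and $m$ derivations, the bound is a tower of
exponentials of height $O(m^2)$ with a polynomial in $m,n,r$ on top. We prove a
similar bound for the length to which a differential kernel must be prolonged to
guarantee a solution. The earlier bounds came from effectively given sequences
of lower sets and grow like the Ackermann function. It follows that the
differential Nullstellensatz has a primitive recursive bound, which is elementary
for each fixed number of derivations.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we study the lower sets in $\Nat^m$ that come from partial
differential equations. Let $K$ be a field of characteristic zero with commuting
derivations $\dd_1,\ldots,\dd_m$, and let $R=K\{y_1,\ldots,y_n\}$ be the
polynomial ring over $K$ in the \emph{derivatives} $\dd^\beta y_i$, where
$\beta\in\Nat^m$ and $i\in[n]=\{1,\ldots,n\}$. The derivatives form $n$ disjoint
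copies of the partial order $\Nat^m$, and a \emph{lower set} is a downward closed
subset. The \emph{order} of $\dd^\beta y_i$ is
$|\beta|=\beta_1+\cdots+\beta_m$, and $R_t$ is the subalgebra generated by the
derivatives of order at most $t$.

For $F\subseteq R$, we write $[F]_b$ for the ideal of $R$ generated by the
$\dd^\gamma f$ with $f\in F$ and $|\gamma|\le b$, and we put
$[F]=\bigcup_b[F]_b$. A \emph{component} of $F$ is a minimal prime over $[F]$; it
is again a differential ideal. A \emph{ranking} is a total order on the
derivatives such that $v<\dd_jv$, and $v<w$ implies $\dd_jv<\dd_jw$. See
\cite{Kolchin} for background.

We need two more notions:

\begin{defn}
Given a prime differential ideal $P$ and a ranking, a derivative is
\emph{parametric} if its residue modulo $P$ is transcendental over the field
generated over $K$ by the residues of the smaller derivatives. The parametric
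derivatives form a lower set, denoted $E(P)$.

A \emph{differential kernel of length $T$} is a prime ideal $\pp$ of $R_T$ with
$\dd_j(\pp\cap R_{T-1})\subseteq\pp$ for all $j$. We write $\pp_t=\pp\cap R_t$.
\end{defn}

Thus $E(P)$ records which Taylor coefficients of a generic solution can be chosen
freely, while a kernel is a system that shows no new consequences up to order
$T$. Let $\exp_k$ be the $k$-fold iterate of $x\mapsto2^x$, and for $m,n,r\ge1$
put
\[ \tau=\tau(m,n,r)=\exp_{m(m+1)/2}\bigl((4mnr)^4\bigr). \]
Our results are as follows:

\begin{thm}
\label{kernelthm}
If $\pp$ is a differential kernel of length $\tau$, then there is a prime
differential ideal $Q$ of $R$ with $Q\cap R_r=\pp_r$.
\end{thm}

\begin{thm}
\label{lowerthm}
Let $P$ be a component of a set $F\subseteq R_r$. Then
\[ P=\{f\in R: ef\in[P\cap R_\tau]\text{ for some }e\in R_\tau\setminus P\}. \]
Moreover, for every ranking, each minimal element of the complement of $E(P)$ has
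order at most $2^\tau$.
\end{thm}

\begin{thm}
\label{nullthm}
Let $F\subseteq R_r$ consist of polynomials of degree at most $d$, where
$d\ge3$. If $1\in[F]$, then $1\in[F]_b$ for $b=d^{\,\exp_2(\tau)}$.
\end{thm}

The problem of finding a bound as in Theorem~\ref{nullthm}, known as the
effective differential Nullstellensatz, goes back to Seidenberg \cite{Seid}.
Golubitsky, Kondratieva, Ovchinnikov and Szanto \cite{GKOS} gave the first
general explicit bound, in terms of the Ackermann function. Pierce \cite{Pierce}
proved that some length depending only on $m,n,r$ suffices in
Theorem~\ref{kernelthm}, and Gustavson, Kondratieva and Ovchinnikov \cite{GKO}
based a bound for the Nullstellensatz on his theorem. Pierce's length was
estimated in \cite{FL,LO,GL}. The best estimate known to us is that of Gustavson
and Le\'on S\'anchez \cite{GL}. It is $r$ for $m=1$ and $2^nr$ for $m=2$, but it
is a tower of height about $n$ for $m=3$, and it rises by one level of the
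Ackermann hierarchy with each further derivation. The known general bounds for
$E(P)$ and for Kolchin's dimension polynomials grow in the same way
\cite{GL,LS}.

This growth comes from the theory of well partial orders. One follows the lower
set of parametric derivatives as the order increases, and waits for a long
stretch in which it does not change. The changes form an effectively given bad
sequence in a well partial order of type $\omega^mn$, and such sequences really
can have Ackermannian length \cite{MS}. Altman and Weiermann \cite{AW}, answering
a question of Aschenbrenner and Pong \cite{AP}, computed the type of the set of
all lower sets in $\Nat^m$. They also showed, for $m=2$, that effectively given
bad sequences of lower sets reach the corresponding Hardy function. Our theorems
show that differential equations do not inherit this kind of complexity. To our
knowledge they give the first primitive recursive bounds for these three
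problems, and the first elementary ones for any fixed $m\ge3$.

We do not determine the optimal bounds. For $m\le2$ those of \cite{GL} are better
than ours. Linear equations with constant coefficients force doubly exponential
growth in $m$ in Theorem~\ref{lowerthm}, by the examples of Mayr and Meyer
\cite{MM}, and we do not know whether a tower of fixed height suffices.

The new step is in Section~\ref{secbox}. We replace the derivatives of bounded
order by a box whose sides have very different lengths. The number of events to
be avoided in the $j$th direction then depends only on the first $j-1$ sides. In
a suitable box, all the equations are controlled by at most $n$ of them, up to
errors that are quadratic in the equations \emph{of the same box}. For a single
direction this is close to Kolchin's method of singling out one derivation
\cite[Chapter IV]{Kolchin}.

In Section~\ref{seckernel} we follow the scheme of the Cartan--K\"ahler theorem
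\cite{BCG}: we solve those few equations starting from a hyperplane, and obtain
the others by uniqueness. This gives Theorem~\ref{kernelthm} by induction on $m$.
In Section~\ref{seccomp} we deduce Theorem~\ref{lowerthm}, using a counting
argument of Dub\'e \cite{Dube}, and in Section~\ref{secapp} we deduce
Theorem~\ref{nullthm}.

\section{Bounded lower sets of derivatives}
\label{secbox}

In this section we choose the box and find the relations among the equations
that it contains. We start by fixing some constants.

\begin{notn}
\label{constants}
Given $m,n,r\ge1$, put $S_1=r$ and define recursively
\[ z_j=2mn\prod_{i<j}(S_i+1)\quad(1\le j\le m+1),\qquad
S_j=r\,z_j^{\,z_j^2}\quad(2\le j\le m). \]
Put $S=(S_1,\ldots,S_m)$, $\sigma=|S|$ and $s=7m^3n^2\sigma$.
\end{notn}

The box will be supplied by the following lemma on lower sets.

\begin{lem}
\label{gap}
For each $k\in[m]$, let $\mathscr L_k$ be a family of at most $z_k/(2m)$ lower
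sets in $\Nat^m$. Then there are $h,H\in\Nat^m$ with
$(r,\ldots,r)\le h\le H\le S$ and $H_j=z_jh_j$ for $j\ge2$, such that whenever
$X\in\mathscr L_k$, $b\le H$ and $b\notin X$, also
\[ (b_1,\ldots,b_{k-1},\min(b_k,h_k),h_{k+1},\ldots,h_m)\notin X. \]
\end{lem}

\begin{proof}
We choose $h_j$ and $H_j$ for $j=m,m-1,\ldots,2$ in turn. For each
$X\in\mathscr L_1\cup\cdots\cup\mathscr L_j$ and each
$(b_1,\ldots,b_{j-1})\le(S_1,\ldots,S_{j-1})$, mark the least $t$, if there is
one, for which
\begin{equation}
\label{mark}
(b_1,\ldots,b_{j-1},t,h_{j+1},\ldots,h_m)\notin X.
\end{equation}
At most $(z_j/2)^2$ numbers are marked. So one of the intervals
$(rz_j^e,rz_j^{e+1}]$ with $0\le e<z_j^2$ contains no mark; call it $(h_j,H_j]$.
If \eqref{mark} holds for some $t\le H_j$, it then holds for $\min(t,h_j)$, and
hence for $h_j$. The same is trivially true for $j=1$ if we put $h_1=H_1=r$.
Applying this for $j=m,m-1,\ldots,k$ proves the lemma.
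\end{proof}

\subsection{Relations inside a box}

For the rest of the section, let $\pp$ be a differential kernel of length
$T\ge s$, and let $L$ be the fraction field of $R_T/\pp$. We write $\bar f$ for
the image of $f\in R_T$ in $L$. The \emph{differential} $df$ is the vector,
indexed by the derivatives $v$, with entries $\overline{\dd f/\dd v}$.

If $B$ is a set of derivatives of order at most $T$, put $\pp_B=\pp\cap K[B]$.
Given a ranking, call $v\in B$ \emph{principal in $B$} if $\bar v$ is algebraic
over $K(\bar w:w\in B,\ w<v)$. Call $g\in\pp$ an \emph{equation for $v$} if $v$
is the highest derivative occurring in $g$ and $\dd g/\dd v\notin\pp$. We recall
some standard facts:

\begin{lem}
\label{smooth}
With this notation:
\begin{enumerate}
\item The dimension of the $L$-span of $\{df:f\in\pp_B\}$ is the number of
derivatives that are principal in $B$.
\item If $f\in\pp_B$ and $df=0$, then $ef\in\pp_B^2$ for some
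$e\in K[B]\setminus\pp$.
\item If $v$ is principal in $B$, then $\pp_B$ contains an equation for $v$.
\item If $g\in\pp_t$ is an equation for $v$ and $t+|\gamma|\le T$, then
$\dd^\gamma g$ is an equation for $\dd^\gamma v$. Equations for distinct
derivatives have linearly independent differentials.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathfrak m$ and $\kappa$ be the maximal ideal and the residue field of the
localization of $K[B]$ at $\pp_B$. In characteristic zero the sequence
$0\to\mathfrak m/\mathfrak m^2\to\kappa^B\to\Omega_{\kappa/K}\to0$ is exact, and
the residues of the nonprincipal derivatives form a transcendence basis of
$\kappa$ over $K$. This gives (1) and (2). For (3), clear denominators in the
minimal polynomial of $\bar v$. For (4), note that if $\gamma\ne0$, then
$\dd^\gamma g$ is $(\dd g/\dd v)\dd^\gamma v$ plus a polynomial in derivatives
below $\dd^\gamma v$. The highest nonzero entry of the differential of an
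equation for $v$ is at $v$, which gives the independence.
\end{proof}

We will find relations by counting dimensions, using the inequality
\begin{equation}
\label{count}
(q+1)\prod_j(1-\varepsilon_j)>q.
\end{equation}
It holds if there are at most $m$ factors and $0\le\varepsilon_j<1/(m(q+1))$,
since the product is at least $1-\sum_j\varepsilon_j$.

A linear relation among differentials of elements of $\pp_B$, or among some of
their entries, can be taken with coefficients in $K[B]/\pp_B$. We always lift
these coefficients to $K[B]$, lifting zero to zero. Since $d(cf)=\bar c\,df$ for
$f\in\pp$, the relation becomes a statement about the differential of a single
element of $\pp_B$.

\begin{defn}
An operator $\Lambda=\sum_{|\gamma|\le e}c_\gamma\dd^\gamma$ with $e\le s$ and
$c_\gamma\in R_s$ is \emph{proper} if $c_\gamma\notin\pp$ for some $\gamma$ with
$|\gamma|=e$.
\end{defn}

\begin{prop}
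\label{boxprop}
There are finite subsets $G_1,\ldots,G_m$ and $G=G_{m+1}$ of $\pp_\sigma$ with
the following properties.
\begin{enumerate}
\item The ideal generated by $G$ contains $\pp_r$ and all the $G_k$.
\item For each $k\in[m]$ and $a\in G_{k+1}$ there is a proper operator
$\Lambda_a$ with
\begin{equation}
\label{relation}
\Lambda_aa\in[G_k]_s+\pp_s[G]_s.
\end{equation}
\item For some $I\subseteq[n]$ and some ranking, $G_1=\{g_i:i\in I\}$, where
$g_i$ is an equation for a derivative of $y_i$.
\end{enumerate}
\end{prop}

\begin{proof}
For $b\le S$, let $B(b)$ be the box $\{\dd^\beta y_i:\beta\le b,\ i\in[n]\}$.
For $k\in[m]$, let $<_k$ be the ranking that orders the derivatives
$\dd^\beta y_i$ lexicographically by $(\beta_k,i,\beta_1,\ldots,\beta_m)$. We
say \emph{$k$-principal} for principal with respect to $<_k$, and we call
$(i,\beta_1,\ldots,\beta_{k-1})$ the \emph{$k$-prefix} of $\dd^\beta y_i$.

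There are $z_k/(2m)$ possible $k$-prefixes $\pi$ in $B(S)$. For each of them,
the set of $b\le S$ such that no derivative with $k$-prefix $\pi$ is
$k$-principal in $B(b)$ is a lower set. Let $\mathscr L_k$ consist of these lower
sets, take $h$ and $H$ from Lemma~\ref{gap}, and put
\[ B_k=B(H_1,\ldots,H_k,h_{k+1},\ldots,h_m)\quad(0\le k\le m),\qquad B=B_m. \]
Let $G$ be a finite generating set of $\pp_B$. Since all $H_j\ge r$, we have
$\pp_r\subseteq\pp_B$.

Now fix $k\in[m]$. Let $\pi$ range over the $k$-prefixes of the derivatives that
are $k$-principal in $B$, and let $t_\pi$ be the least value of $\beta_k$ among
those with prefix $\pi$. Since $<_k$ compares $\beta_k$ first, a derivative
attaining this value is also $k$-principal in
$B(H_1,\ldots,H_{k-1},t_\pi,H_{k+1},\ldots,H_m)$. By Lemma~\ref{gap}, some
derivative $v_\pi$ with prefix $\pi$ is $k$-principal in
\[ B(H_1,\ldots,H_{k-1},\min(t_\pi,h_k),h_{k+1},\ldots,h_m). \]
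It is then $k$-principal in $B$ as well, so its $k$th exponent equals $t_\pi$,
and $t_\pi\le h_k$. Choose an equation $g_\pi$ for $v_\pi$ in the variables of
this last box, and let $G_k$ be the set of the $g_\pi$. Then
$G_k\subseteq\pp_{B_{k-1}}$. This gives (1), and it gives (3) because a
$1$-prefix is just an index $i$.

It remains to prove (2). Consider the polynomials $\dd_k^tg_\pi$ with
$0\le t\le H_k-t_\pi$, and let $q$ be their number. They lie in $\pp_{B_k}$.
By the choice of the $t_\pi$, the derivatives that are $k$-principal in $B$ have
at most $q$ different values of $(i,\beta_1,\ldots,\beta_k)$. So by
Lemma~\ref{smooth}(1), the differentials of the elements of $\pp_B$ span a space
of dimension at most
\[ q\prod_{j>k}(H_j+1). \]

Let $a\in G_{k+1}$, so that $a\in\pp_{B_k}$. Apply to $a$, and to each of the
$q$ polynomials above, all the $\dd^\gamma$ with $\gamma_j=0$ for $j\le k$ and
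$\gamma_j\le H_j-h_j$ for $j>k$. We get a list of
\[ (q+1)\prod_{j>k}(H_j-h_j+1) \]
elements of $\pp_B$. For $j>k$ we have $q\le z_j/(2m)$, and therefore
\[ \frac{h_j}{H_j+1}<\frac1{z_j}\le\frac1{m(q+1)}. \]
By \eqref{count}, the differentials of the listed elements are dependent.

The $\dd^\gamma\dd_k^tg_\pi$ are equations for distinct derivatives, so the
dependence must involve some $\dd^\gamma a$. Lifting it, we obtain a proper
operator $\Lambda$ with coefficients in $K[B]$, and an $f\in\pp_B$, such that
$df=0$ and $f-\Lambda a\in[G_k]_s$. By Lemma~\ref{smooth}(2), there is
$e\in K[B]\setminus\pp$ with $ef\in\pp_B^2\subseteq\pp_s[G]_s$. So
$\Lambda_a=e\Lambda$ satisfies \eqref{relation}.
\end{proof}

\subsection{A diagonal subsystem}

Before solving anything, we replace $G_1$ by equations whose linearization is
diagonal. For $f\in R$ and $l\in[n]$, the \emph{linearization of $f$ in $y_l$} is
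the operator
\[ \sum_\beta\frac{\dd f}{\dd(\dd^\beta y_l)}\,\dd^\beta. \]
We will use the identity
\begin{equation}
\label{commute}
\frac{\dd(\dd_jf)}{\dd v}=\dd_j\Bigl(\frac{\dd f}{\dd v}\Bigr)+\frac{\dd f}{\dd w},
\qquad\text{where }\dd_jw=v;
\end{equation}
the last term is omitted if there is no such derivative $w$.

\begin{prop}
\label{diagprop}
There is a set $G_0=\{f_i:i\in I\}\subseteq\pp_s$ with the following properties.
\begin{enumerate}
\item For $i,l\in I$, the linearization of $f_i$ in $y_l$ is congruent,
coefficientwise modulo $\pp_s$, to zero if $l\ne i$, and to a proper operator
$M_i$ if $l=i$.
\item For each $a\in G_1$ there is a proper operator $\Lambda_a$ satisfying
\eqref{relation} with $k=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $q=|I|$; we may assume $q\ge1$. Put $\ell=m(n+1)\sigma$ and
$\ell'=m(n+1)\ell$. All polynomials and operators below have order at most
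$\sigma+m\ell+m\ell'\le s$. We use the ranking from
Proposition~\ref{boxprop}(3).

Fix $i\in I$. Consider the $q(\ell+1)^m$ polynomials $\dd^\gamma g_l$ with
$l\in I$ and all $\gamma_j\le\ell$. They involve at most
$(q-1)(\ell+\sigma+1)^m$ derivatives of the unknowns $y_l$ with
$l\in I\setminus\{i\}$. By \eqref{count}, some nontrivial combination of their
differentials has zero entries at all of these derivatives. Lift it to a
combination $f_i$ of the $\dd^\gamma g_l$. These are equations for distinct
derivatives of the $y_l$ with $l\in I$. So $df_i\ne0$, and its highest nonzero
entry is at such a derivative $w_i$, which can only be a derivative of $y_i$.
This proves (1): we get $M_i$ by deleting the coefficients that lie in $\pp$.

By \eqref{commute} and the definition of a kernel, the highest nonzero entry of
$d(\dd^\gamma f_i)$ is at $\dd^\gamma w_i$. Hence the $d(\dd^\gamma f_i)$ with
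$i\in I$ and all $\gamma_j\le\ell'$ are independent.

Now let $a\in G_1$. The $(q+1)(\ell'+1)^m$ polynomials $\dd^\gamma a$ and
$\dd^\gamma f_i$ with all $\gamma_j\le\ell'$ are $R_s$-linear combinations of the
$q(\ell+\ell'+1)^m$ polynomials $\dd^\gamma g_l$ with all
$\gamma_j\le\ell+\ell'$. By \eqref{count} their differentials are dependent, and
by the previous paragraph the dependence involves some $\dd^\gamma a$. So there
are a proper operator $\Lambda_a$ and a polynomial
\[ f=\sum_{\gamma,l}c_{\gamma,l}\,\dd^\gamma g_l,\qquad c_{\gamma,l}\in R_s, \]
with $df=0$ and $f-\Lambda_aa\in[G_0]_s$. Since the $d(\dd^\gamma g_l)$ are
independent, all $c_{\gamma,l}$ lie in $\pp$. Thus
$f\in\pp_s[G_1]_s\subseteq\pp_s[G]_s$, which proves (2).
\end{proof}

\section{Solutions of long differential kernels}
\label{seckernel}

In this section we prove Theorem~\ref{kernelthm}. We obtain it from a more
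precise statement, which will also be used for Theorem~\ref{lowerthm}. Put
$T(0,n,r)=r$, and for $m\ge1$, with $s$ as in Notation~\ref{constants}, put
\[ T(m,n,r)=r'+T\bigl(m-1,\,n(r'+1),\,s\bigr),\qquad\text{where }r'=(m+5)s. \]

\begin{thm}
\label{approx}
Let $\pp$ be a differential kernel of length $T=T(m,n,r)$, let $L$ be the
fraction field of $R_T/\pp$, and let $A$ be a commutative $L$-algebra. Let
$\varphi:R\to A$ be a ring homomorphism extending $R_T\to L\to A$, and let $\jj$
be an ideal of $A$ containing $\varphi([\pp])$. Then there is a ring homomorphism
$\varphi':R\to A$ such that
\[ \varphi'([\pp_r])=0,\qquad\varphi'=\varphi\text{ on }R_r,\qquad
\varphi'\equiv\varphi\pmod\jj. \]
\end{thm}

\subsection{Extension from a hyperplane}

Assume $m\ge1$, and apply Propositions~\ref{boxprop} and~\ref{diagprop} to $\pp$.
We get finitely many proper operators $\Lambda_a$ and $M_i$. Each has a nonzero
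leading form $\sum_{|\gamma|=e}\bar c_\gamma\xi^\gamma$ over $L$. Choose a
nonzero $\xi\in\mathbb Q^m$ at which none of these forms vanishes. Then choose a
new basis $\dd'_1,\ldots,\dd'_m$ of the rational combinations of the derivations,
such that each $\dd_j$ has coefficient $\xi_j$ on $\dd'_m$.

This change does not affect the rings $R_t$, the ideals $[F]_b$, the
linearizations, or the property of being a kernel. So we drop the primes and
assume that each $\Lambda_a$ and each $M_i$ has the form
\begin{equation}
\label{monic}
c\,\dd_m^e+(\text{terms of lower degree in }\dd_m),\qquad
c\in R_s\setminus\pp,\quad e\le s.
\end{equation}

We translate homomorphisms into power series in the usual way. A $K$-algebra
homomorphism $\psi:R\to A$ gives a ring homomorphism
\[ R\to A[[x]]=A[[x_1,\ldots,x_m]],\qquad
f\mapsto\sum_\beta\psi(\dd^\beta f)\frac{x^\beta}{\beta!}, \]
which turns $\dd_j$ into $\dd/\dd x_j$. The images $u=(u_1,\ldots,u_n)$ of the
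$y_i$ can be arbitrary, and they determine $\psi$. We write $f(u)$ for the image
of $f$. For a series $w$, let $\val w\in\Nat\cup\{\infty\}$ be its order of
vanishing in $x_m$; for a tuple, take the minimum. Congruences of series modulo
$\jj$ are meant coefficientwise.

We need the formal Cauchy--Kovalevskaya theorem in the linear case:

\begin{lem}
\label{ck}
Let $\Lambda=c\,\dd_m^e+(\text{terms of lower degree in }\dd_m)$ have
coefficients in $A[[x]]$, with $c$ a unit. Then $\Lambda$ maps $x_m^eA[[x]]$
bijectively onto $A[[x]]$. For $w\in x_m^eA[[x]]$ we have
$\val w=e+\val\Lambda w$, and $\Lambda w\equiv0\pmod\jj$ implies
$w\equiv0\pmod\jj$.
\end{lem}

\begin{proof}
Write $w=\sum_jw_jx_m^j$ with $w_j\in A[[x_1,\ldots,x_{m-1}]]$. The coefficient
of $x_m^j$ in $\Lambda w$ is a unit times $w_{j+e}$, plus a linear differential
expression in $w_0,\ldots,w_{j+e-1}$. All the claims follow by induction on $j$.
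\end{proof}

\begin{prop}
\label{extend}
Put $N=(m+4)s$. Let $u$ correspond to a homomorphism that agrees with $\varphi$
on $R_s$. Suppose that $\val f(u)\ge N$ and $f(u)\equiv0\pmod\jj$ for all
$f\in\pp_s$. Then there is $u'$ with $\val(u'-u)\ge N$ and $u'\equiv u\pmod\jj$
such that $f(u')=0$ for all $f\in\pp_r$.
\end{prop}

\begin{proof}
Call $\tilde u$ \emph{close} if $\val(\tilde u-u)\ge N$ and
$\tilde u\equiv u\pmod\jj$. In that case $\val(f(\tilde u)-f(u))\ge N-s$ for all
$f\in R_s$. So
\begin{equation}
\label{close}
\val f(\tilde u)\ge N-s\qquad\text{for }f\in\pp_s,
\end{equation}
while for $c\in R_s\setminus\pp$ the series $c(\tilde u)$ has the invertible
constant term $\varphi(c)$. By \eqref{monic}, Lemma~\ref{ck} applies to the
$\Lambda_a$ and $M_i$ with their coefficients evaluated at $\tilde u$.

We first solve the equations of $G_0$ by Newton's method. Suppose that $\tilde u$
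is close and that $\val f_i(\tilde u)\ge N+j$ for all $i\in I$, where $j\ge0$.
This holds for $\tilde u=u$ and $j=0$. By Lemma~\ref{ck} we can solve
\[ M_i\delta_i=-f_i(\tilde u)\qquad(i\in I) \]
with $\val\delta_i\ge N+j$ and $\delta_i\equiv0\pmod\jj$. Put $\delta_l=0$ for
$l\notin I$. Then $\tilde u+\delta$ is close.

By Taylor's formula and Proposition~\ref{diagprop}(1), $f_i(\tilde u+\delta)$ is
a sum of multiples of products
\[ f(\tilde u)\,\dd^\gamma\delta_l\qquad\text{and}\qquad
\dd^\gamma\delta_l\,\dd^{\gamma'}\delta_{l'}, \]
where $f\in\pp_s$ and $|\gamma|,|\gamma'|\le s$. Hence
\[ \val f_i(\tilde u+\delta)\ge(N-s)+(N+j-s)\ge N+j+1. \]
Iterating and taking the $x_m$-adic limit, we get a close $u'$ with $f_i(u')=0$
for all $i\in I$.

We now show that $u'$ satisfies all of $G$. Suppose not, and let $\mu<\infty$ be
the least value of $\val a(u')$ for $a\in G$. By \eqref{close},
\[ \val f(u')\ge\mu+N-2s\qquad\text{for }f\in\pp_s[G]_s. \]
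We claim that, for $0\le k\le m+1$,
\[ \val a(u')\ge\mu+N-(k+2)s\qquad\text{for }a\in G_k. \]
This is clear for $k=0$. Assume it for some $k\le m$, and let $a\in G_{k+1}$.
Then \eqref{relation} gives
\[ \val\,(\Lambda_aa)(u')\ge\mu+N-(k+3)s. \]
Also $\val a(u')\ge N-s\ge s$ by \eqref{close}. So Lemma~\ref{ck} applies to
$w=a(u')$ and gives $\val a(u')\ge\val\,(\Lambda_aa)(u')$, proving the claim.

For $k=m+1$ the claim says that $\mu\ge\mu+s$, a contradiction. So $a(u')=0$ for
all $a\in G$, and the result follows from Proposition~\ref{boxprop}(1).
\end{proof}

\subsection{The induction on the number of derivations}

\begin{proof}[Proof of Theorem~\ref{approx}]
If $m=0$, take $\varphi'=\varphi$. Let $m\ge1$, and choose the basis of
derivations as above. Let $R'\subseteq R$ be the subalgebra generated by the
$\dd^\beta y_i$ with $\beta_m\le r'$. It is the ring of differential polynomials,
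for $\dd_1,\ldots,\dd_{m-1}$, in the $n(r'+1)$ unknowns $\dd_m^jy_i$ with
$j\le r'$.

Put $T'=T-r'=T(m-1,n(r'+1),s)$. Then $R'_{T'}\subseteq R_T$, and
$\pp'=\pp\cap R'_{T'}$ is a differential kernel of length $T'$ for $R'$. By the
inductive hypothesis, there is a homomorphism $\psi:R'\to A$ that agrees with
$\varphi$ on $R'_s$, is congruent to $\varphi$ modulo $\jj$, and kills the
differential ideal of $R'$ generated by $\pp'_s$. Extend $\psi$ to $R$ by letting
it agree with $\varphi$ on the remaining derivatives, and let $u$ be the
corresponding tuple of series.

We check the hypotheses of Proposition~\ref{extend}. First, $\psi=\varphi$ on
$R_s$, since $R_s\subseteq R'_s$. Next let $f\in\pp_s$. As $r'=s+N$, we have
$\dd_m^jf\in\pp'_s$ for all $j<N$. Hence $\psi(\dd^\beta f)=0$ whenever
$\beta_m<N$, that is, $\val f(u)\ge N$. Finally,
$\psi(\dd^\beta f)\equiv\varphi(\dd^\beta f)\equiv0\pmod\jj$ for all $\beta$.

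Let $\varphi'$ correspond to the tuple $u'$ given by the proposition. It kills
$[\pp_r]$ and is congruent to $\varphi$ modulo $\jj$. Since $N>r$, it agrees with
$\psi$, and so with $\varphi$, on $R_r$.
\end{proof}

\subsection{The size of the bound}

It remains to compare $T(m,n,r)$ with $\tau$. Let $\Phi(x)=2^{x^3}$, and write
$\Phi^k$ for its $k$-fold iterate.

\begin{lem}
\label{size}
For $m,n,r\ge1$, put $W=\Phi^{m(m+1)/2}\bigl(2mn(r+1)\bigr)$. Then
$T(m,n,r)\le W$ and $W^4\le\tau(m,n,r)$.
\end{lem}

\begin{proof}
We have $z_2=2mn(r+1)\ge4$. For $2\le j\le m$ we have $2r\le z_j$, and so
\[ z_{j+1}=z_j(S_j+1)\le z_j^{\,z_j^2+2}\le\Phi(z_j). \]
Thus $z=z_{m+1}$ satisfies $2mn\sigma\le z\le\Phi^{m-1}(z_2)$. It follows that
$s\le z^3$ and $r'\le3z^4$. If $m=1$, then $T(1,n,r)=r'+s\le\Phi(z)=W$. If
$m\ge2$, then
\[ r'+2(m-1)n(r'+1)(s+1)\le9z^8\le\Phi(z)\le\Phi^m(z_2). \]
Since $x+\Phi^k(y)\le\Phi^k(x+y)$ for natural numbers $x,y$, the first inequality
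follows by induction on $m$. For the second, use $\Phi(x)^4\le2^{x^4}$ for
$x\ge4$, together with $z_2\le4mnr$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{kernelthm}]
By Lemma~\ref{size} we may truncate $\pp$ to length $T=T(m,n,r)$. Apply
Theorem~\ref{approx} with $A=\jj=L$ and any extension $\varphi$ of $R_T\to L$,
and let $u'$ correspond to $\varphi'$. Then $Q=\{f\in R:f(u')=0\}$ is a prime
differential ideal containing $\pp_r$. Conversely, if $f\in Q\cap R_r$, then
$\bar f=\varphi'(f)=0$, so $f\in\pp_r$.
\end{proof}

\section{The lower set of a component}
\label{seccomp}

In this section we prove Theorem~\ref{lowerthm}. Its first assertion comes
directly from Theorem~\ref{approx} and reduces the second to a linear problem.
For the linear problem we use the argument of Dub\'e \cite{Dube}, which was
carried over to rings of differential operators by Aschenbrenner and Leykin
\cite{AL}. We include the version we need, stated in terms of lower sets.

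\subsection{Decomposing lower sets into cones}

A \emph{cone} in $\Nat^k$ is a set $\alpha+\Nat^C$, where $\alpha\in\Nat^k$,
$C\subseteq[k]$, and $\Nat^C$ consists of the vectors supported on $C$. Its
\emph{dimension} is $|C|$. For $X\subseteq\Nat^k$, put
$X(\zeta)=\sum_{\beta\in X}\zeta^{|\beta|}$.

\begin{lem}[after \cite{Dube}]
\label{cones}
Every lower set $X$ in $\Nat^k$ has a partition into finitely many cones such
that:
\begin{enumerate}
\item for each cone $\alpha+\Nat^C$ of the partition, at least $|\alpha|$ of the
cones have dimension at least $|C|$;
\item if $\beta$ is minimal in $\Nat^k\setminus X$, then there are at least
$|\beta|$ cones.
\end{enumerate}
\end{lem}

\begin{proof}
We induct on $k$, and then on $X$ under inclusion, which is well-founded by
Dickson's lemma. The cases $X=\emptyset$ and $X=\Nat^k$ are trivial. Otherwise
choose $C$ of largest size with $\Nat^C\subseteq X$, and choose $j\notin C$.
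With $e_j$ the $j$th unit vector, put
\[ X_0=\{\beta\in X:\beta_j=0\},\qquad X_1=\{\beta:\beta+e_j\in X\}. \]
Then $X_0$ is a lower set in a copy of $\Nat^{k-1}$. Also $X_1$ is a lower set
properly contained in $X$, since $\Nat^{C\cup\{j\}}\not\subseteq X$.

Partition $X$ by the cones of $X_0$ together with the cones of $X_1$ shifted by
$e_j$. No cone in $X$ has dimension above $|C|$, and some cone of $X_0$ has
dimension $|C|$, because $\Nat^C\subseteq X_0$. This cone pays for the shift,
which proves (1). It also gives (2), since a minimal element outside $X$ is either
minimal outside $X_0$ in $\Nat^{k-1}$, or is $e_j$ plus a minimal element outside
$X_1$.
\end{proof}

\begin{lem}
\label{dube}
Let $n,T\ge1$, and let $X_1,\ldots,X_n,Y_1,\ldots,Y_q$ be lower sets in $\Nat^k$
with
\[ \sum_{i=1}^nX_i(\zeta)+\zeta^T\sum_{l=1}^qY_l(\zeta)=\frac n{(1-\zeta)^k}. \]
If $\beta$ is minimal in $\Nat^k\setminus X_i$ for some $i$, then
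$|\beta|\le(n+T)^{(k+2)^k}$.
\end{lem}

\begin{proof}
Partition all these sets as in Lemma~\ref{cones}, and let $N_j$ be the total
number of cones of dimension at least $j$. A cone of dimension $j$ contributes
$\zeta^e/(1-\zeta)^j$ to the left side, where $e\le T+N_j$. Expand in powers of
$1-\zeta$. The coefficient of $(1-\zeta)^{-k}$ gives $N_k=n$.

For $0\le j<k$, a cone of dimension $j$ contributes $1$ to the coefficient of
$(1-\zeta)^{-j}$, and a cone of dimension $j'>j$ contributes
$\pm\binom e{j'-j}$. Hence
\[ N_j-N_{j+1}\le N_{j+1}(T+N_{j+1})^k, \]
and so $T+N_j\le(T+N_{j+1})^{k+2}$. Therefore $N_0\le(n+T)^{(k+2)^k}$, and
Lemma~\ref{cones}(2) finishes the proof.
\end{proof}

\subsection{Bounding the parametric derivatives}

\begin{proof}[Proof of Theorem~\ref{lowerthm}]
Let $T=T(m,n,r)$ and $\pp=P\cap R_T$, which is a differential kernel. Put
\[ P'=\{f\in R:ef\in[\pp]\text{ for some }e\in R_T\setminus\pp\}\subseteq P. \]
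We apply Theorem~\ref{approx} to $A=L\otimes_{R_T}R$, the natural map
$\varphi:R\to A$, and the ideal $\jj$ generated by $\varphi([\pp])$. The ring $A$
is a polynomial ring over $L$, so it is a domain. The ring $A/\jj$ is the
localization of $R/[\pp]$ at $R_T\setminus\pp$, so $\varphi^{-1}(\jj)=P'$. Since
$\varphi'\equiv\varphi\pmod\jj$, we get
\[ [F]\subseteq[\pp_r]\subseteq\ker\varphi'\subseteq P'\subseteq P. \]
But $\ker\varphi'$ is prime and $P$ is minimal over $[F]$. Thus $P=P'$, and the
first assertion follows because $T\le\tau$.

For the second, let $L_P$ be the fraction field of $R/P$, and let
$D=L_P[\dd_1,\ldots,\dd_m]$ be the ring of linear differential operators over it.
Let $D_t$ consist of the operators of order at most $t$. We identify $D^n$ with
the vector space over $L_P$ whose basis is the set of derivatives, so that
$df\in D^n$ for each $f\in R$. By \eqref{commute}, $d(\dd_jf)=\dd_j\,df$.

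The span $V$ of $\{df:f\in P\}$ is therefore a left submodule of $D^n$. Since
$P=P'$, it is generated by finitely many $\omega_1,\ldots,\omega_q\in(D_T)^n$.
We have $D^n/V=\Omega_{L_P/K}$, and the characteristic is zero. So a derivative
lies outside $E(P)$ exactly when it is the highest derivative in some element
of $V$.

Put $V_t=\sum_lD_{t-T}\,\omega_l\subseteq(D_t)^n$, with $V_t=0$ for $t<T$. Let
$X_i$ be the set of $(\beta,e)\in\Nat^{m+1}$ such that $\dd^\beta y_i$ is not the
highest derivative in any element of $V_{|\beta|+e}$. It is a lower set, since
$V_{t+1}$ contains $V_t$ and each $\dd_jV_t$. The coefficient of $\zeta^t$ in
$\sum_iX_i(\zeta)$ is the codimension of $V_t$ in $(D_t)^n$.

Make the same construction in $D^q$, for any ranking, with $V_t$ replaced by the
space of relations among the $\omega_l$ that lie in $(D_t)^q$. This gives lower
sets $Y_1,\ldots,Y_q$ such that the coefficient of $\zeta^t$ in
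$\sum_lY_l(\zeta)$ is $\dim V_{t+T}$. So Lemma~\ref{dube} applies with $k=m+1$.

Finally, $\dd^\beta y_i\notin E(P)$ if and only if $(\beta,e)\notin X_i$ for some
$e$. Hence the minimal derivatives outside $E(P)$ have order at most
$(n+T)^{(m+3)^{m+1}}$. With $W$ as in Lemma~\ref{size}, we have $n+T\le2^W$ and
$(m+3)^{m+1}\le\Phi(4m)\le W$. So this order is at most $2^{W^2}\le2^\tau$.
\end{proof}

For a ranking that compares orders first, the Kolchin polynomial of $P$ counts
the elements of $E(P)$ of order at most $t$, for large $t$. By the theorem,
$E(P)$ is a disjoint union of at most $n(2^\tau+1)^m$ cones, each with its apex
in $[0,2^\tau]^m$. So for fixed $m$, all coefficients of the Kolchin polynomial
are bounded by an elementary function of $n$ and $r$.

\section{Application to the differential Nullstellensatz}
\label{secapp}

We now turn to Theorem~\ref{nullthm}. The passage from kernels to the
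Nullstellensatz is a descent on dimension, of the kind used in \cite{DJS,GKO}.

We use the following results from commutative algebra. Varieties are affine and
defined over $K$, and the degree of a variety is the sum of the degrees of its
irreducible components over the algebraic closure. Let $\nu\ge2$ and $d\ge3$.
\begin{itemize}
\item Polynomials of degree at most $d$ in $\nu$ variables define a variety of
degree at most $d^\nu$. Taking the closure of a linear projection does not
increase the degree. A variety of degree at most $d$ is the zero set of
polynomials of degree at most $d$ (Heintz \cite{Heintz}).
\item If an ideal in $\nu$ variables is generated by polynomials of degree at
most $d$, and $f$ lies in its radical, then $f^{d^\nu}$ lies in the ideal
(Koll\'ar \cite{Kollar}, Jelonek \cite{Jelonek}).
\end{itemize}

We also need a consequence of the first item. If $Z$ has degree at most $d$ and
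$\mathfrak q$ is the prime ideal of a $K$-irreducible component $Z'$ of $Z$, then
the polynomials of degree at most $d$ vanishing on $Z$ generate $\mathfrak q$
after localization at $\mathfrak q$. To see this, choose a transcendence basis
for $Z'$ among the coordinates. The minimal polynomials of the other coordinates
have total degree at most $\deg Z'$, and they generate $\mathfrak q$ locally.
Now multiply them by a polynomial of degree at most $\deg Z-\deg Z'$ that
vanishes on the other components and not on $Z'$.

\begin{proof}[Proof of Theorem~\ref{nullthm}]
Let $T=T(m,n,r)$, so that $T>r$, and let $\nu=n\binom{T+m}m$ be the number of
variables of $R_T$. Since $1\in[F]$, Theorem~\ref{approx} with $A=L$ shows that
no differential kernel of length $T$ contains $F$.

Put $d_i=d^{\nu^i}$. We define sets $F_i\subseteq R_{T-1}$ of polynomials of
degree at most $d_i$, starting from $F_0=F$. Let $J_i$ be the ideal of $R_T$
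generated by $F_i,\dd_1F_i,\ldots,\dd_mF_i$, and let $Z_{i+1}$ be the zero set of
$J_i\cap R_{T-1}$. Then $\deg Z_{i+1}\le d_{i+1}$. Let $F_{i+1}$ consist of all
polynomials in $R_{T-1}$ of degree at most $d_{i+1}$ that vanish on $Z_{i+1}$.
Then $F_i\subseteq F_{i+1}$, the zero set of $F_{i+1}$ is $Z_{i+1}$, and
$Z_1\supseteq Z_2\supseteq\cdots$.

We claim that $\dim Z_{i+1}<\dim Z_i$ whenever $Z_i\ne\emptyset$. Otherwise the
two varieties have a common $K$-irreducible component, with prime ideal
$\mathfrak q$. As $\mathfrak q$ is minimal over $J_i\cap R_{T-1}$, there is a
prime $\pp\supseteq J_i$ with $\pp\cap R_{T-1}=\mathfrak q$. For
$f\in\mathfrak q$, choose $e\in R_{T-1}\setminus\mathfrak q$ with
$ef\in F_iR_{T-1}$. Then $e\,\dd_jf+f\,\dd_je\in J_i$, and so $\dd_jf\in\pp$.
Thus $\pp$ is a kernel of length $T$ containing $F$, which is impossible. This
proves the claim. Since $\dim Z_1<\nu$, we conclude that $Z_{\nu+1}=\emptyset$
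and $1\in F_{\nu+1}$.

Now let $b\ge\prod_{i=1}^{\nu+1}2d_i$, and suppose that $1\notin[F]_b$. Take a
homomorphism from $R$ to a field that kills $[F]_b$, and let $u$ be the
corresponding tuple of power series. Let $\mu_i$ be the least order of vanishing
of $f(u)$ at the origin, for $f\in F_i$. Then $\mu_0>b$. For $f\in F_{i+1}$ we
have $f^{d_{i+1}}\in J_i$. So if $\mu_i\ge2$, then
\[ \mu_{i+1}\ge\frac{\mu_i-1}{d_{i+1}}\ge\frac{\mu_i}{2d_{i+1}}. \]
By induction $\mu_i\ge\prod_{j=i+1}^{\nu+1}2d_j$, and in particular
$\mu_{\nu+1}\ge1$. This contradicts $1\in F_{\nu+1}$.

It remains to estimate the product, which is at most $d^{\nu^{\nu+3}}$. With $W$
as in Lemma~\ref{size}, we have $\nu\le n(T+1)^m\le2^{W+W^2}$, and so
$2\nu^2\le2^{W^4}\le2^\tau$. Hence $\nu^{\nu+3}\le2^{2\nu^2}\le\exp_2(\tau)$, as
required.
\end{proof}

The usual trick gives the strong form as well. Suppose that $f\in R_r$ has degree
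less than $d$ and lies in the radical of $[F]$. Adjoin a new unknown $y_{n+1}$
and the equation $1-y_{n+1}f$, and let $b$ be the bound of Theorem~\ref{nullthm}
for this system. Then $f$ lies in the radical of $[F]_b$. Indeed, a homomorphism
to a field that killed $[F]_b$ but not $f$ could be extended by setting
$u_{n+1}=1/f(u)$, contradicting the theorem.

\end{document}
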